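# Hölder statistical stability, with exponent almost 1/2, for Hénon maps of Benedicks–Carleson type

Claude

*Autonomous unpublished manuscript*

**Abstract.** The SRB measure of the Hénon map is known to depend continuously on the parameters within the Benedicks–Carleson set. We prove that the dependence is uniformly Hölder, with an exponent that tends to $1/2$ as the constants of the Benedicks–Carleson construction tend to their limiting values. The estimate holds in the Wasserstein distance and in the sliced total variation distance. For the latter we prove an almost matching lower bound. The Lyapunov exponents, entropy and dimension of the SRB measure are Hölder with the same exponent.

## 1. Introduction

Let $f_{a,b}(x,y)=(1-ax^2+y,\,bx)$. Benedicks and Carleson [BC] constructed a positive measure set $\mathcal B$ of parameters near $(2,0)$ for which $f_{a,b}$ has a strange attractor. Benedicks and Young [BY1] proved that these maps have a unique SRB measure $\nu_{a,b}$.

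**Previous results.** Alves, Carvalho and Freitas proved that $(a,b)\mapsto\nu_{a,b}$ is weak\* continuous on $\mathcal B$ [ACF1], and later that its entropy is continuous [ACF2]. Neither theorem gives a modulus of continuity. To my knowledge they are the best known results for this family.

In dimension one, Baladi, Benedicks and Schnellmann [BBS] obtained the modulus $|t-t_0|^{1/2}|\log|t-t_0||^{\Gamma}$ for transversal unimodal families, on suitable sets of Collet–Eckmann parameters. They also proved a lower bound of order $|t-t_0|^{1/2}$ along certain sequences, and they raised the analogous problem for the Hénon family. Ruelle [R2] discusses the effect of tangencies heuristically.

**The parameter set.** The set $\mathcal B\subset[a_0,a_1]\times(0,b_0]$ depends on constants chosen in the following order:

1. a growth exponent $c<\log2$, as close to $\log 2$ as desired;
2. a small recurrence exponent $\alpha$, and $\beta=14\alpha$;
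3. a small width $\delta=e^{-\Delta}$ for the critical strip;
4. numbers $a_0<a_1<2$ close to $2$;
5. a small $b_0>0$.

Throughout, fix $0<\kappa\le10^{-3}$. We take $c\ge\log2-\kappa$, and we take $\alpha,\delta,2-a_0,b_0$ each sufficiently small in terms of $\kappa$ and the earlier constants. No parameters are excluded beyond those excluded in [BC].

**New results.** Let $W_1$ be the Wasserstein distance and $\ell_\theta(x,y)=x\cos\theta+y\sin\theta$. Define the *sliced total variation distance*
$$d_{\rm sl}(\nu,\nu')=\frac1\pi\int_0^\pi\|(\ell_\theta)_*(\nu-\nu')\|_{TV}\,d\theta .$$

**Theorem A.** *There is $C$ such that for all $(a,b),(a',b')\in\mathcal B$,*
$$W_1(\nu_{a,b},\nu_{a',b'})+d_{\rm sl}(\nu_{a,b},\nu_{a',b'})\le C\,(|a-a'|+|b-b'|)^{\frac12-31\kappa}.$$
*In particular, $\int\varphi\,d\nu_{a,b}$ is Hölder on $\mathcal B$ with this exponent for every Lipschitz $\varphi$.*

**Theorem B.** *There is $C$ such that for all $(a,b),(a',b)\in\mathcal B$,*
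$$d_{\rm sl}(\nu_{a,b},\nu_{a',b})\ge C^{-1}\,(b\,|a-a'|)^{\frac12+4\kappa}.$$

**Theorem C.** *For every $b_1>0$, the Lyapunov exponents, the entropy and the Hausdorff dimension of $\nu_{a,b}$ are Hölder with exponent $\frac12-31\kappa$ on $\mathcal B\cap\{b\ge b_1\}$.*

Thus the exponent for $d_{\rm sl}$ is optimal up to $35\kappa$. We do not claim a corresponding lower bound for $W_1$ or for a fixed smooth observable.

**Method.** We do not compare the critical sets or the towers of two maps. Section 3 bounds a fractional moment of the loss of expansion along orbits of a single map. Section 4 deduces that the $n$-th image of a smooth measure on an unstable curve moves by $O(n^3\varepsilon^{1/2-15\kappa})$ under any $C^1$ perturbation of size $\varepsilon$. Section 5 uses strong dissipation to show that this measure approximately regenerates within time $\varepsilon^{-2\kappa}$. The resulting renewal equation determines the SRB measure to the required accuracy.

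Shadowing most orbits in order to study response is an idea of Dolgopyat [D]. Fractional moments of an inverse operator are familiar from Aizenman and Molchanov [AM]. The splitting of densities in Section 5 is in the spirit of Nummelin [N].

## 2. Setting and quoted facts

The letter $K$ denotes constants depending only on $\kappa,c,\alpha,\delta$. The letter $C$ denotes constants that may also depend on $a_0,a_1,b_0$. Neither depends on the point $(a,b)\in\mathcal B$. We may assume
$$\beta\le\kappa,\qquad Kb_0\le e^{-1/\kappa}$$
for each of the finitely many constants $K$ below. Write $f=f_{a,b}$ and $\nu=\nu_{a,b}$.

### 2.1. Elementary facts

The rectangle $R=[-1-2b_0,1+2b_0]\times[-2b_0,2b_0]$ satisfies $f(R)\subset R$. On it, $\|Df\|\le5$ and $\|D^2f\|\le4$. It contains the unstable manifold $W$ of the fixed point near $(1/2,0)$, and hence the support of $\nu$. We write $\tau$ for a unit tangent vector to $W$.

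Over $J_0=[-0.2,0.8]$, the branch of $W$ through the fixed point is the graph of $h=bH$, where
$$x=1-aH(x)^2+bH(H(x)).\tag{1}$$
The function $H$ is smooth in $(x,a,b)$ up to $b=0$, where it equals $\sqrt{(1-x)/a}$. This is the unstable manifold theorem for the smooth family $(x,u)\mapsto(1-ax^2+bu,x)$. In particular,
$$H(J_0)\subset(0.3,0.8),\qquad -0.8\le H'\le-0.3 .$$

Let $I=[0.4,0.6]$. For $t\in I$ put
$$\gamma_n(t)=f^n(t,h(t)),\qquad w_n=|\gamma_n'|,\qquad \tau_n=\gamma_n'/w_n .$$
Let $\mathbb P$ be normalized Lebesgue measure on $I$, with expectation $\mathbb E$.

### 2.2. Facts from Benedicks–Carleson theory

We use only the following facts about $\mathcal B$. They are from [BC, BY1, BY2], and their constants are uniform on $\mathcal B$. A summary is in [ACF1, §§3–4].

Orbits in $W$ are divided into free and bound periods. A *free return* is a free point $z$ in the strip $\{|x|<\delta\}$. It is assigned a critical point $\zeta\in W$ and a bound period $p$, after which $f^pz$ is free again. Put $d=|z-\zeta|$.

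**(F1) Free periods** ([BY1, Lemma 1, Corollary 1]; [ACF1, §§3.2, 3.6]). Free arcs are graphs over the $x$-axis with slope at most $2b/\delta$. There is $c_0>0$ such that, if $z$ is free and $z,\dots,f^{k-1}z$ are outside the strip, then $|Df^k(z)\tau|\ge K^{-1}e^{c_0k}$. The factor $K^{-1}$ can be omitted if $f^kz$ is in the strip.

**(F2) Free returns** ([BY1, Corollary 1, Lemma 3]; [ACF1, §3.6]). If $z$ is a free return with $e^{-m-1}\le d\le e^{-m}$, then $m/2\le p\le5m$, and
$$|Df^j(z)\tau|\ge K^{-1}d\,e^{cj}\ \ (0\le j<p),\qquad |Df^p(z)\tau|\ge e^{cp/3},$$
$$|Df^{-j}(z)\tau|\le K\ \ (j\ge0).$$

**(F3) Binding** ([BC, §6]; [ACF1, §§3.4–3.5]; see also [WY, §4.1]). Critical points satisfy $|Df^j(\zeta)\tau|\le(Kb)^j$. A free return is in *tangential position*: $z-\zeta=x'\tau(\zeta)+y'\tau(\zeta)^\perp$ with $|y'|\le x'^2$.

Let $\hat p(z)$ be the first $j$ with $|f^jz-f^j\zeta|\ge e^{-\beta j}$. The bound period is obtained from $\hat p$ by making it constant on each returning arc, and adjusting it by a proportion $O(\alpha)$ so that bound periods are nested. In particular, $p\ge(1-\kappa)\hat p(z')-K$ for some $z'\in W$ in tangential position with $|z'-\zeta|\le Kd$.

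**(F4) Subdivision and distortion** ([BY1, Lemma 7, Proposition 2]; [ACF1, §§3.5–3.6]). A free arc meeting the strip has one critical point $\zeta$ serving all its points. On each side of $\zeta$, the part of the arc at horizontal distance between $e^{-m-1}$ and $e^{-m}$ from $\zeta$ is divided into $m^2$ equal intervals $I_{m,j}$, for $m\ge\Delta$.

The standard subdivision starts with the *piece* $\gamma_0(I)$. A piece is iterated until the first later time at which it is free and contains a full $I_{m,j}$. At its earlier free returns it lies in some $5I_{m,j}$ and is not cut. At that first time it is cut into new pieces, with short end intervals adjoined to their neighbours. The new pieces are of two kinds:

- *cells of depth $m$*, which contain some $I_{m,j}$ and lie in $5I_{m,j}$;
- at most two *outer arcs*, outside the strip, of length at least $K^{-1}$.

Outer arcs and $\gamma_0(I)$ are given depth $\Delta$. As usual, the edge of the strip is understood up to one outermost interval $I_{\Delta,j}$.

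This gives refining partitions $\mathcal P_0=\{I\},\mathcal P_1,\dots$ of $I$ into intervals (mod 0), times $0=T_0<T_1<\cdots$, and depths $m_i$. The functions $T_i,T_{i+1},m_i$ are constant on each $\omega\in\mathcal P_i$, and $\gamma_{T_i}(\omega)$ is a piece of depth $m_i$. The distortion estimate states that
$$\sup_\omega w_n\le K\inf_\omega w_n\qquad(\omega\in\mathcal P_i,\ n=T_i\text{ or }T_{i+1}).$$

**(F5) Typical points** ([BY1]; [BY2, Proposition A]; [ACF2, §2]). The measure $\nu$ is ergodic, with exponents $\lambda^+>0>\lambda^-$. The stable manifolds of the points of any set of full $\nu$-measure meet $W$ in a set of positive length.

The last statement holds because $\nu$ is the normalized saturation of a measure on the Benedicks–Young horseshoe, and the projection of that measure to $W$ along stable leaves is absolutely continuous.

## 3. Losses of expansion

Define
$$D_n(t)=\max_{0\le j\le k\le n}\frac{w_j(t)}{w_k(t)} .$$
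The aim of this section is to bound a moment of $D_n$ of order almost one.

**Lemma 1.** *On $R$ we have $\|Df^j\|\le C(2e^\kappa)^j$ for all $j\ge0$.*

*Proof.* Let $q(x)=1-ax^2$, let $r>1$ solve $ar^2=1+r$, and put $g(x)=(r^2-x^2)^{-1/2}$. For $|x|<r$,
$$r^2-q(x)^2=a(r^2-x^2)(r-1+ax^2)\ge a^2x^2(r^2-x^2).$$
Hence $g(q(x))|q'(x)|\le2g(x)$.

The number $r-1$ is bounded below in terms of $a_1$. For small $b_0$ and $(x,y)\in R$, the numbers $x$, $q(x)$ and $q(x)+y$ have modulus at most $(1+r)/2$. In that range $1/2\le g\le B$, with $B$ depending only on $a_1$.

In the norm $g(x)|v_1|+B|v_2|$, the derivative $Df(x,y)$ therefore has norm at most
$$2\,\frac{g(q(x)+y)}{g(q(x))}+2Bb .$$
This is at most $2e^\kappa$ when $b_0$ is small. ∎

**Lemma 2.** *At a free return, $|Df^j(z)\tau|\ge K^{-1}de^{cj}$ also holds for $j=p$. Moreover,*
$$|Df^p(z)\tau|\ge C^{-1}d^{-1+15\kappa}.$$

*Proof.* The inverse of $Df(x,y)$ sends $(v_1,v_2)$ to $(v_2/b,\ v_1+2axv_2/b)$. The tangent at the free point $f^pz$ has slope at most $2b/\delta$. Hence $|Df^{p-1}(z)\tau|\le K|Df^p(z)\tau|$, which gives the first claim.

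For the second claim we may assume that $m$ in (F2) is large. Take $z'$ from (F3) and $l=\lceil\kappa m\rceil$. For $j\le l$ we have $|f^jz'-f^j\zeta|\le K5^jd<e^{-\beta j}$, so $\hat p=\hat p(z')>l$. Since $\|D^2f^l\|\le25^l$, Taylor's formula and (F3) give
$$|f^lz'-f^l\zeta|\le K\big(d(Kb)^l+25^ld^2\big)\le Ke^{-(2-4\kappa)m}.$$
Lemma 1 and the convexity of $R$ now give
$$e^{-\kappa\hat p}\le C(2e^\kappa)^{\hat p}e^{-(2-4\kappa)m}.$$
Consequently,
$$cp\ge\frac{(\log2-\kappa)(1-\kappa)(2-4\kappa)}{\log2+2\kappa}\,m-C\ge(2-15\kappa)m-C .$$
Insert this into the first claim. ∎

By concatenating the estimates in (F1) and (F2), we obtain, with $c'=\min(c_0,c/3)$,
$$w_k\ge K^{-1}e^{c'(k-j)}w_j\quad\text{whenever } j\le k \text{ are free times.}\tag{2}$$

**Lemma 3.** *The following hold.*

(a) *$T_{i+1}-T_i\le Km_i$, and every free return at a time in $[T_i,T_{i+1})$ has $d\ge K^{-1}e^{-m_i}$.*

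(b) *$\mathbb E(m_{i+1}\mid\mathcal P_i)\le0.9\,m_i+K_0$, where $K_0$ is a constant of type $K$.*

(c) *$\mathbb P(\max_{i\le n}m_i>M)\le C(n+1)e^{-(1-16\kappa)M}$.*

(d) *Wherever $m_0,\dots,m_i\le M$, we have $D_n\le Ce^{(1+10\kappa)M}$ for $n<T_{i+1}$.*

*Proof.* Let $\omega\in\mathcal P_i$, $m=m_i$ and $\omega^*=\gamma_{T_{i+1}}(\omega)$. The piece $\gamma_{T_i}(\omega)$ has length at least $K^{-1}e^{-m}m^{-2}$. Free arcs have length at most $3$. So (2) gives the time bound in (a).

For a cell, the first bound period expands by at least $K^{-1}e^{cm/6}$, and $c/6>0.11$. By (2), every free image of $\omega$ at a time in $(T_i,T_{i+1}]$ has length at least $K^{-1}e^{-0.9m}$. For the other pieces this follows directly from (2). At a free return strictly between $T_i$ and $T_{i+1}$, the image lies in some $5I_{m',j}$, whose length is at most $Kd$. This proves (a), the case of time $T_i$ being immediate.

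Using also Lemma 2 for the first bound period, we have the two bounds
$$|\omega^*|\ge K^{-1}e^{-0.9m},\qquad|\omega^*|\ge C^{-1}e^{-16\kappa m}.$$
The pieces of $\omega^*$ of depth at least $u$ have total length at most $Ke^{-u}$. By bounded distortion,
$$\mathbb P(m_{i+1}\ge u\mid\omega)\le Ke^{-u}/|\omega^*| .$$
The first bound on $|\omega^*|$ gives (b). The second gives (c), on summing over the first index at which the depth exceeds $M$. (This is the argument of [BY2, Lemma 4].)

For (d), let $j\le k\le n$, and let $r\le k$ be the last free return time, with bound period $p$. If there is none, then $w_j\le Kw_k$ by (F1).

By (F2), $w_j\le Kw_r$ for $j\le r$, so we may assume $j\ge r$. If $k>r+p$, then $w_{\max(j,r+p)}\le Kw_k$ by (F1). So it suffices to treat $r\le j\le k\le r+p$. In that case Lemmas 1 and 2 give
$$\frac{w_j}{w_k}\le\frac{C(2e^\kappa)^{k-r}}{d\,e^{c(k-r)}}\le Cd^{-1}e^{2\kappa p}\le Cd^{-1-10\kappa}.$$
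Now apply (a). ∎

Put
$$\sigma=\tfrac12-15\kappa .$$
We have $n<T_{n+1}$ and $2\sigma(1+3\kappa)(1+10\kappa)<1-16\kappa$. Parts (c) and (d) therefore imply
$$\mathbb E\big(D_n^{\,2\sigma(1+3\kappa)}\big)\le C(n+1).\tag{3}$$

## 4. Stability over finite times

### 4.1. A boundary value problem

Fix $n\ge0$ and $\ell=\ell_\theta$. For $Z=(z_0,\dots,z_n)$ with $z_0=(x_0,y_0)$, define
$$\Phi(Z)=\big(y_0-h(x_0),\ z_1-f(z_0),\ \dots,\ z_n-f(z_{n-1}),\ \ell(z_n)\big)\in\mathbb R^{2n+2}.$$
In both the source and the target we use the maximum of the Euclidean norms of the blocks. Then $D\Phi$ is $4$-Lipschitz. Put
$$Z(t)=(\gamma_0(t),\dots,\gamma_n(t)),\qquad F=\ell\circ\gamma_n,\qquad L(t)=D\Phi(Z(t)).$$
Thus $\Phi(Z(t))=(0,\dots,0,F(t))$.

Take $x_0$ and the first $2n+1$ components of $\Phi$ as new coordinates. This change of variables is triangular with Jacobian one. It shows that
$$\det L(t)=-F'(t).\tag{4}$$

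**Lemma 4.** *If $\ell(\tau_n)\ne0$, then*
$$\|L^{-1}\|\le\Gamma:=\frac{16(n+1)D_n^{1+3\kappa}}{|\ell(\tau_n)|},\qquad |F''|\le 8(n+1)\,\Gamma D_nw_n\,|F'| .$$

*Proof.* Write $D=D_n$ and $\lambda_j=w_{j+1}/w_j$. In the frames $(\tau_j,\tau_j^\perp)$ and $(\tau_{j+1},\tau_{j+1}^\perp)$, the matrix $Df(\gamma_j)$ is upper triangular. Its diagonal entries are $\lambda_j$ and $-b/\lambda_j$, and all its entries have modulus at most $5$.

Suppose $\|L(v_0,\dots,v_n)\|\le1$, and write $v_j=u_j\tau_j+s_j\tau_j^\perp$. Then
$$|s_0|\le1,\qquad|s_{j+1}|\le\frac b{\lambda_j}|s_j|+1,$$
$$|u_n|\le\frac{1+|s_n|}{|\ell(\tau_n)|},\qquad|u_{j+1}-\lambda_ju_j|\le5|s_j|+1 .$$
Since $b^{3\kappa}\le e^{-3}$, solving forward gives
$$|s_k|\le\sum_{j\le k}b^{k-j}\frac{w_j}{w_k}\le\sum_{i\ge0}\min(5^i,b^iD)\le D^{3\kappa}\sum_{i\ge0}(5b^{3\kappa})^i\le2D^{3\kappa}.$$
Solving backward gives
$$|u_j|\le\frac{w_j}{w_n}|u_n|+\sum_{k=j}^{n-1}\frac{w_j}{w_{k+1}}(5|s_k|+1)\le\frac{3D^{1+3\kappa}}{|\ell(\tau_n)|}+11nD^{1+3\kappa}.$$
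This proves the first bound.

By (4), $F''/F'=\operatorname{tr}(L^{-1}L')$. Also $\|L'\|\le4\max_jw_j\le4Dw_n$. The trace is at most $2n+2$ times the operator norm, and the second bound follows. ∎

### 4.2. Matching orbits

To treat Lyapunov exponents as well, we work on $X=\mathbb R^2\times\mathbb{RP}^1$. Regard $\ell_\theta$ as a function on $X$. For a signed measure $\mu$ on $X$ put
$$\|\mu\|=\sup\Big\{\int\varphi\,d\mu:\ |\varphi|\le1,\ \operatorname{Lip}\varphi\le1\Big\}+\frac1\pi\int_0^\pi\|(\ell_\theta)_*\mu\|_{TV}\,d\theta .$$
This norm is at most $2\|\mu\|_{TV}$. By Fatou's lemma it is lower semicontinuous under weak convergence.

For a probability density $\rho$ on $I$, let $\mu_n^\rho$ be the image of $\rho\,dt$ under $t\mapsto(\gamma_n(t),[\gamma_n'(t)])$. Let $\psi$ be the symmetric tent-shaped probability density supported on $[0.45,0.55]$. Write $\mu_n=\mu_n^\psi$.

**Proposition 5.** *Let $\tilde f$ be any $C^1$ diffeomorphism of the plane, and let $\tilde h\in C^1(I)$. Suppose that*
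$$\|\tilde f-f\|_{C^1([-2,2]^2)}\le\varepsilon,\qquad\|\tilde h-h\|_{C^1(I)}\le\varepsilon .$$
*Define $\tilde\mu_n$ like $\mu_n$, using $\tilde\gamma_n(t)=\tilde f^n(t,\tilde h(t))$. Then for all $n\ge0$,*
$$\|\tilde\mu_n-\mu_n\|\le C(n+1)^3\varepsilon^\sigma .$$

*Proof.* Fix $\theta$, and define $\tilde\Phi,\tilde Z,\tilde F,\tilde L$ from $\tilde f,\tilde h$. The maps $\tilde\Phi$ and $\Phi$ differ by at most $\varepsilon$, and so do their derivatives. Set
$$\eta(t)=(n+1)\varepsilon\Gamma(t)^2,\qquad G=\{t\in(0.45,0.55):\eta(t)<1/100\}.$$
The set $G$ is open.

*The matching map.* Let $t\in G$. On the ball of radius $2\varepsilon\Gamma$ about $Z(t)$ we have $\|D\tilde\Phi-L(t)\|\le9\varepsilon\Gamma$. Consider on this ball the map
$$Z\mapsto Z-L(t)^{-1}\big(\tilde\Phi(Z)-\Phi(Z(t))\big).$$
It moves the centre by at most $\varepsilon\Gamma$, and its Lipschitz constant is at most $9\varepsilon\Gamma^2<0.09$. So it has a unique fixed point, which lies in the interior of the ball.

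This fixed point is an orbit $\tilde Z(\chi(t))$ with $\chi(t)\in I$. It satisfies
$$\tilde F(\chi(t))=F(t),\qquad\|\tilde Z(\chi(t))-Z(t)\|\le2\varepsilon\Gamma(t)\le2\eta(t).\tag{5}$$
By the implicit function theorem and uniqueness, $\chi$ is $C^1$ on $G$.

*Injectivity.* Suppose $\chi(t_1)=\chi(t_2)$ and $\Gamma(t_1)\ge\Gamma(t_2)$. Then $\Phi(Z(t_1))=\Phi(Z(t_2))$, and $Z(t_2)$ lies in the ball of radius $4\varepsilon\Gamma(t_1)$ about $Z(t_1)$. On this ball,
$$\|L(t_1)^{-1}D\Phi-\mathrm{Id}\|\le16\varepsilon\Gamma(t_1)^2<1 .$$
So $\Phi$ is injective there, and $t_1=t_2$.

*The Jacobian.* Formula (4) holds for both systems, so
$$\frac{\tilde F'(\chi(t))}{F'(t)}=\det\Big(\mathrm{Id}+L(t)^{-1}\big(\tilde L(\chi(t))-L(t)\big)\Big).\tag{6}$$
This differs from $1$ by at most $(1+9\varepsilon\Gamma^2)^{2n+2}-1\le20\eta$. Differentiating the identity in (5), we get $\chi'=1+O(\eta)$.

*Tangent directions.* Keep the same two orbits, but replace $\ell$ in (6) by either of the two unit functionals making angles $\pm\pi/4$ with $\tau_n(t)$. By Lemma 4, the corresponding inverse has norm at most $\sqrt2\,\Gamma$. The difference $\tilde L-L$ is unchanged. Both ratios are therefore $1+O(\eta)$, and so
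$$|\tilde\gamma_n'(\chi(t))-\gamma_n'(t)|\le C\eta\,|\gamma_n'(t)|.\tag{7}$$

*Conclusion.* Put $\mathcal E(\theta)=\mathbb E\min(1,\eta)$. Since $\chi$ is injective, a change of variables gives
$$\|\chi_*(1_G\psi\,dt)-\psi\,dt\|_{TV}\le2\int_G|\psi(\chi)\chi'-\psi|+\int_{I\setminus G}\psi\le C\mathcal E(\theta).$$
By (5) and (7), matched points of $X$ are $O(\eta)$ apart and have exactly the same value of $\ell_\theta$. Thus both the first term of $\|\tilde\mu_n-\mu_n\|$ and $\|(\ell_\theta)_*(\tilde\mu_n-\mu_n)\|_{TV}$ are at most $C\mathcal E(\theta)$.

Finally, $\min(1,\eta)\le\eta^\sigma$, and $\int_0^\pi|\cos\theta|^{-2\sigma}d\theta<\infty$ because $2\sigma<1$. By Fubini's theorem and (3),
$$\int_0^\pi\mathcal E(\theta)\,d\theta\le C(n+1)^{3\sigma+1}\varepsilon^\sigma .\qquad∎$$

## 5. Approximate regeneration

Put $M_0=2(1+10K_0)$, with $K_0$ from Lemma 3(b).

**Lemma 6.** *There is $n_0\le K$ with the following property. Let $\omega\in\mathcal P_i$ have $m_i\le M_0$. Let $k\ge0$ and $n=T_i+n_0+k$. Then $\omega$ contains an interval $J$ such that $\gamma_n(J)$ is the graph over $I$ of a function $\tilde h$ with*
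$$\|\tilde h-h\|_{C^1}\le(2b)^k .$$
*On $J$ we have $w_n\le K3^k/|\omega|$ and $D_n\le KD_{T_i}$.*

*Proof.* The piece $\gamma_{T_i}(\omega)$ is a graph in $R$, of length at least $K^{-1}$ and slope at most $2b/\delta$.

The $n_0$-th iterate of $x\mapsto1-2x^2$ has finitely many monotonicity intervals. Each has length at most $\pi2^{-n_0}$ and is mapped onto $[-1,1]$, with nonzero derivative in its interior. Choose $n_0\le K$ so that the projection of the piece must contain one of them.

As $(a_0,b_0)\to(2,0)$, the restriction of $f^{n_0}$ to the piece converges in $C^1$ to this one-dimensional iterate, uniformly in the piece. By the order of choice of constants, the piece therefore has a subarc mapped by $f^{n_0}$ onto a graph over $I$ of $C^1$ norm at most $0.01$. The derivative along this subarc lies between $K^{-1}$ and $K$. Since $\|Df\|\le5$, the same holds for the intermediate iterates.

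Now let $u$ be any function on $I$ with $\|u\|_{C^1}\le0.01$. The map $X_u(x)=1-ax^2+u(x)$ covers $I$ and satisfies $1.5\le|X_u'|\le2.5$. So the image of the graph of $u$ contains the graph over $I$ of $bX_u^{-1}$. This graph transform fixes $h$.

Let $e=\|u-h\|_{C^1}$. Then $|X_u^{-1}-X_h^{-1}|\le e/1.5$. Since $|X_h''|\le5$,
$$|(X_u^{-1})'-(X_h^{-1})'|\le\frac{e+5e/1.5}{1.5^2}\le2e .$$
Thus the transform multiplies the $C^1$ distance to $h$ by at most $2b$. It expands arc length by a factor between $1$ and $3$.

Apply it $k$ times. The remaining claims follow, because $w_{T_i}\le K/|\omega|$ by bounded distortion. ∎

For small $\varepsilon>0$ put
$$N=N(\varepsilon)=\lceil\varepsilon^{-2\kappa}\rceil .$$
Set $\mu_n=0$ for $n<0$.

**Proposition 7.** *Let $\rho$ be a Lipschitz probability density on $I$. For all small $\varepsilon$ there is a probability vector $(p_1,\dots,p_N)$ such that*
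$$\mu_n^\rho=\sum_{i=1}^Np_i\,\mu_{n-i}+P_n+E_n\qquad(n\ge0).\tag{8}$$
*Here $P_n$ is a positive measure of mass at most one, $P_n=0$ for $n\ge N$, and*
$$\|E_n\|\le C(n+1)^3\varepsilon^\sigma .$$
*The constant and the threshold for $\varepsilon$ may depend on $\operatorname{Lip}\rho$, but are uniform on $\mathcal B$.*

*Proof.* **Step 1: scales.** Put $M=\lceil\log(1/\varepsilon)\rceil$ and $k=\lceil\kappa M\rceil$. Then
$$(2b)^k\le\varepsilon,\qquad3^k\le C\varepsilon^{-1.1\kappa}.$$
Put also
$$Q=\lceil6M/c'\rceil,\qquad u=3^{-k}/C_1,\qquad A=1+\lceil16M/u\rceil,$$
where $C_1$ is a large constant fixed in Step 2.

Call the atoms of $\mathcal P_{jQ}$ the atoms of *stage $j$*. Such an atom is *tame* if $m_0,\dots,m_{jQ}\le M$ on it. It is *ripe* if it is tame and $m_{jQ}\le M_0$.

Let $\omega^-$ be a tame atom of stage $j-1$. Its piece has length at least $K^{-1}e^{-M}M^{-2}$. By (2) and bounded distortion, every stage $j$ atom $\omega\subset\omega^-$ satisfies
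$$\frac{|\omega|}{|\omega^-|}\le KM^2e^Me^{-c'Q}\le\varepsilon^4.\tag{9}$$
By Lemma 3(b), $\mathbb E(m_{jQ}\mid\omega^-)\le0.9^QM+10K_0\le M_0/2$. Hence
$$\mathbb P(m_{jQ}\le M_0\mid\omega^-)\ge\tfrac12.\tag{10}$$

**Step 2: the densities to be removed.** Let $\omega$ be a ripe atom of stage $j$, where $1\le j\le A$. Lemma 6 gives an interval $J\subset\omega$ and a time $n_\omega=T_{jQ}+n_0+k$. By Lemma 3(a),
$$n_\omega\le KMAQ\le CM^3\varepsilon^{-1.1\kappa}\le N .$$
In particular, $AQ\le N$.

Let $\xi:J\to I$ be the first coordinate of $\gamma_{n_\omega}$. Put $\psi_\omega=\psi(\xi)|\xi'|$ on $J$, and $\psi_\omega=0$ elsewhere. This is a Lipschitz probability density. Its image at time $n_\omega$ is the measure $\psi\,dx$ on a graph that is $\varepsilon$-close to $h$ in $C^1$. Proposition 5, with $\tilde f=f$, gives
$$\|\mu_n^{\psi_\omega}-\mu_{n-n_\omega}\|\le C(n+1)^3\varepsilon^\sigma\qquad(n\ge n_\omega).\tag{11}$$

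Put $\phi_\omega=u|\omega|\psi_\omega$. Since $|\xi'|\le K3^k/|\omega|$, we can fix $C_1$ so that $\phi_\omega\le1/2$.

On $J$ we have $D_{n_\omega}\le C\varepsilon^{-1-10\kappa}$, by Lemmas 3(d) and 6. Lemma 4, with $\theta=0$, gives $|\xi''|\le CN^2D_{n_\omega}^{2+3\kappa}|\xi'|^2$. Therefore
$$\operatorname{Lip}\phi_\omega\le\frac{C\,3^kN^2\varepsilon^{-(1+10\kappa)(2+3\kappa)}}{|\omega|}\le\frac{\varepsilon^{-3}}{4|\omega|}.\tag{12}$$

**Step 3: removal.** Put $\rho_0=\rho+\varepsilon$. For $1\le j\le A$ define
$$\rho_j=\rho_{j-1}-\sum_{\omega\text{ ripe of stage }j}\big(\inf_\omega\rho_{j-1}\big)\,\phi_\omega .$$
Then $\rho_{j-1}/2\le\rho_j\le\rho_{j-1}$. We claim that on every tame atom $\omega$ of stage $j$,
$$\operatorname{Lip}(\log\rho_j|_\omega)\le\varepsilon^{-3}/|\omega|.\tag{13}$$
This holds for $j=0$. Suppose it holds at stage $j-1$. By (9), $\operatorname{Lip}(\log\rho_{j-1}|_\omega)\le\varepsilon/|\omega|$. In particular,
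$$\sup_\omega\rho_{j-1}\le2\inf_\omega\rho_{j-1}.\tag{14}$$
If $\omega$ is not ripe, (13) follows at once. If it is ripe, then (12) gives
$$\frac{|\rho_j'|}{\rho_j}\le\frac{2|\rho_{j-1}'|}{\rho_{j-1}}+2|\phi_\omega'|\le\frac{\varepsilon^{-3}}{|\omega|}.$$
This proves the claim.

**Step 4: almost all mass is removed.** Let $V_j$ be the integral of $\rho_j$ over the tame atoms of stage $j$. Let $j\ge2$, and let $\omega^-$ be tame of stage $j-1$.

By (14) and $\rho_{j-2}/2\le\rho_{j-1}\le\rho_{j-2}$, the function $\rho_{j-1}$ varies by a factor at most $4$ on $\omega^-$. By (10), the stage $j$ atoms with $m_{jQ}\le M_0$ therefore carry at least $1/8$ of its mass on $\omega^-$.

If such an atom is not tame, none of its mass is counted in $V_j$. If it is tame, then it is ripe, and by (14) a proportion at least $u/2$ of its mass is removed. Hence $V_j\le(1-u/16)V_{j-1}$, and so $V_A\le2\varepsilon$.

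By Lemma 3(c), the atoms of stage $A$ that are not tame have total length at most $CN\varepsilon^{1-16\kappa}$. Thus $\int\rho_A\le C\varepsilon^{1/2}$.

After normalizing the removed masses, we obtain weights $c_\omega\ge0$, indexed by the ripe atoms of stages $1,\dots,A$, such that
$$\sum c_\omega=1,\qquad\Big\|\rho-\sum c_\omega\psi_\omega\Big\|_{L^1}\le C\varepsilon^{1/2}.$$
Set $p_i=\sum_{n_\omega=i}c_\omega$ and $P_n=\sum_{n_\omega>n}c_\omega\mu_n^{\psi_\omega}$. Then (8) follows from (11). ∎

## 6. Proofs of Theorems A and C

Put $\sigma'=\sigma-16\kappa=\frac12-31\kappa$. For a probability vector $q=(q_j)$, write $(q*\mu)_n=\sum_jq_j\mu_{n-j}$. The next statement is an approximate form of Kac's formula. It requires no aperiodicity.

**Proposition 8.** *There is a probability measure $\hat\nu$ on $R\times\mathbb{RP}^1$ with the following properties, uniformly on $\mathcal B$.*

(a) *For every small $\varepsilon$ there is a probability vector $q=(q_0,\dots,q_{N-1})$ such that*
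$$\|(q*\mu)_n-\hat\nu\|\le C\varepsilon^{\sigma'}\qquad(N\le n\le N^2).$$

(b) *For every small $\varepsilon$ and $0\le i\le N$, there is a signed measure $E$ with $\|E\|\le C\varepsilon^{\sigma'}$ and $\hat\nu\ge\mu_i/N+E$.*

(c) *For every probability density $\rho\in L^1(I)$, the averages $\frac1n\sum_{i<n}\mu_i^\rho$ converge to $\hat\nu$.*

*Proof.* Apply Proposition 7 with $\rho=\psi$. Put
$$\bar T=\sum_i ip_i\in[1,N],\qquad q_j=\frac1{\bar T}\sum_{i>j}p_i,\qquad S_n=(q*\mu)_n .$$
Summation by parts and (8) give
$$\bar T\,(S_n-S_{n-1})=\mu_n-\sum_ip_i\mu_{n-i}=P_n+E_n.\tag{15}$$
Write $\nu^\varepsilon=S_N$. Since $P_n=0$ for $n\ge N$,
$$\|S_n-\nu^\varepsilon\|\le CN^8\varepsilon^\sigma\le C\varepsilon^{\sigma'}\qquad(N\le n\le N^2).\tag{16}$$

Let $\varepsilon'\in[\varepsilon/2,\varepsilon]$, with corresponding $N'\le2N$ and $q'$. The measure $(q'*q*\mu)_{N+N'}$ is an average of the $S_n$ with $N\le n\le N+N'$. By (16), it is within $C\varepsilon^{\sigma'}$ of $\nu^\varepsilon$. Since $q'*q=q*q'$, it is also within $C\varepsilon^{\sigma'}$ of $\nu^{\varepsilon'}$. Thus
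$$\|\nu^\varepsilon-\nu^{\varepsilon'}\|\le C\varepsilon^{\sigma'}.$$
Summing over dyadic scales shows that $\nu^\varepsilon$ converges weakly to a probability measure $\hat\nu$ as $\varepsilon\to0$. By lower semicontinuity, $\|\nu^\varepsilon-\hat\nu\|\le C\varepsilon^{\sigma'}$. Together with (16), this proves (a).

Since $P_n\ge0$, equation (15) gives
$$S_N\ge S_i+\bar T^{-1}\sum_{i<n\le N}E_n .$$
Also $S_i\ge q_0\mu_i\ge\mu_i/N$. This proves (b).

For (c), by density we may assume that $\rho$ is Lipschitz. Given a large $n$, take $\varepsilon=n^{-1/(4\kappa)}$, so that $N=\lceil\sqrt n\rceil$. Convolution with a probability vector supported in $[0,N]$ changes an average of $n$ consecutive terms by $O(N/n)$. So (a) gives $\frac1n\sum_{i<n}\mu_i\to\hat\nu$. Likewise, (8) gives
$$\Big\|\frac1n\sum_{i<n}(\mu_i^\rho-\mu_i)\Big\|\le C\big(N/n+n^3\varepsilon^\sigma\big)\to0.\qquad∎$$

**Lemma 9.** *The measure $\hat\nu$ projects to $\nu$, and*
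$$\lambda^+=\int\log\frac{|Df(z)v|}{|v|}\,d\hat\nu(z,[v]).$$

*Proof.* We have $W=\bigcup_n\gamma_n(I)$. So by (F5) there is a set $Y\subset I$ of positive measure such that, for $t\in Y$, the point $\gamma_0(t)$ lies on the stable manifold of a $\nu$-generic, Oseledets regular point. Apply Proposition 8(c) with $\rho=1_Y/|Y|$. Dominated convergence shows that $\hat\nu$ projects to $\nu$.

Forward Lyapunov exponents are constant along such stable manifolds [R1, §4]. Hence, for $t\in Y$, the sequence $\frac1n\log w_n(t)$ converges to $\lambda^+$ or to $\lambda^-$. By (2), applied at the times $T_i$, the limit is $\lambda^+$ for almost every $t\in Y$.

The integral of $\log(|Df(z)v|/|v|)$ against $\frac1n\sum_{i<n}\mu_i^\rho$ equals $\frac1n\int\log(w_n/w_0)\,\rho\,dt$. Letting $n\to\infty$ gives the formula. ∎

**Proof of Theorem A.** Denote by primes the objects belonging to $(a',b')$. Put $\varepsilon=C(|a-a'|+|b-b'|)$, with $C$ large enough that the two maps, and the two functions $h$, are $\varepsilon$-close in $C^1$. We may assume that $\varepsilon$ is small.

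Let $q$ and $q'$ be the vectors given by Proposition 8(a) for the two maps, with this same $\varepsilon$. Averaging that estimate gives
$$\|(q'*q*\mu)_{2N}-\hat\nu\|\le C\varepsilon^{\sigma'},\qquad\|(q*q'*\mu')_{2N}-\hat\nu'\|\le C\varepsilon^{\sigma'}.$$
The weights $q'*q$ and $q*q'$ are equal. By Proposition 5, the two averaged measures therefore differ by at most $CN^3\varepsilon^\sigma$. Hence
$$\|\hat\nu-\hat\nu'\|\le C\varepsilon^{\sigma'}.\tag{17}$$
Project to the bounded set $R$ and use Lemma 9. ∎

**Proof of Theorem C.** For $b\ge b_1$, the integrand in Lemma 9 is bounded and uniformly Lipschitz in $(z,[v],a,b)$ for $z\in R$. By (17), $\lambda^+$ is $\sigma'$-Hölder. So is $\lambda^-=\log b-\lambda^+$.

The entropy of the SRB measure equals $\lambda^+$ [LS]. By Young's formula [Y], its dimension equals
$$1+\frac{\lambda^+}{\lambda^++|\log b|}.$$
Both are therefore $\sigma'$-Hölder. ∎

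## 7. Proof of Theorem B

We show that the outermost fold of the attractor moves with speed of order $b$ as $a$ varies, and that it carries enough mass.

**Step 1: the support lies below the graph of $h$.** We claim that $y\le bH(x)$ whenever $(x,y)\in\operatorname{supp}\nu$ and $x\in J_0$.

Write the backward orbit of such a point as $(x_{-j},bx_{-j-1})$, $j\ge0$. Let $S$ be the supremum of $x_{-1}-H(x_0)$ over all these points. It is finite.

Suppose $x_{-1}>H(x_0)$. Since $ax_{-1}^2=1-x_0+bx_{-2}$, we have $x_{-1}\in(0.3,0.8)\subset J_0$. By (1), and because $H$ is decreasing,
$$a\big(x_{-1}^2-H(x_0)^2\big)=b\big(x_{-2}-H(H(x_0))\big)\le b\big(x_{-2}-H(x_{-1})\big)\le bS .$$
As $a(x_{-1}+H(x_0))\ge1$, this gives $x_{-1}-H(x_0)\le bS$. So $S>0$ would imply $S\le bS$, which is impossible. The claim follows.

**Step 2: the fold moves.** Fix $b$. For $|\theta|\le\pi/4$ put $v=\tan\theta$ and
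$$G_{a,v}(x)=1-ax^2+bH(x)+vbx,\qquad\Xi(a,v)=\max_{J_0}G_{a,v}.$$
We have $-5\le G_{a,v}''\le-3$. The maximum is attained at a point $x_*=O(b)$, and $\Xi\ge G_{a,v}(0)>1$.

The value of the functional $x+vy$ at the point $f(x,y)$ is $1-ax^2+y+vbx$. For $(x,y)\in\operatorname{supp}\nu$ with $x\in J_0$, this is at most $G_{a,v}(x)$ by Step 1. For $x\notin J_0$ it is less than $1$. By invariance of the support,
$$\operatorname{supp}\nu_{a,b}\subset\{x+vy\le\Xi(a,v)\}.\tag{18}$$

The function $\Xi$ is defined and smooth for all $a\in[a_0,a_1]$. Since $\partial_aH(x_*)=-\frac12a^{-3/2}+O(b)$,
$$\partial_a\Xi=-x_*^2+b\,\partial_aH(x_*)\le-b/10.\tag{19}$$

**Step 3: the mass near the fold.** Let $a<a'$. Put $s=\min(s_0,\,b(a'-a)/10)$, where $s_0>0$ is a small constant. Let
$$U_\theta=\{x+vy>\Xi(a,v)-s\}.$$
This half-plane is the preimage of a half-line under $\ell_\theta$. By (18) and (19), $\nu_{a',b}(U_\theta)=0$. Hence
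$$d_{\rm sl}(\nu_{a,b},\nu_{a',b})\ge\frac1\pi\int_{-\pi/4}^{\pi/4}\nu_{a,b}(U_\theta)\,d\theta.\tag{20}$$

We now work with $f_{a,b}$. The map $H$ contracts $J_0$ towards a fixed point near $1/2$. So there is an absolute constant $i$ such that the $i$-th iterate $H^i$ maps $J_0$ into $[0.46,0.54]$, where $\psi\ge1$.

By (1), $\gamma_i(H^i(x))=(x,h(x))$. Also $|(H^i)'|\ge0.3^i$. Thus the projection of $\mu_i$ to the plane dominates the measure $0.3^i\,dx$ on the graph of $h$ over $J_0$.

The point $f(x,h(x))$ lies in $U_\theta$ whenever $|x-x_*|<\sqrt{2s/5}$. Therefore
$$\mu_{i+1}(U_\theta\times\mathbb{RP}^1)\ge C^{-1}\sqrt s .$$

Apply Proposition 8(b) to $\mu_{i+1}$ with $\varepsilon=s^2$, so that $N\le2s^{-4\kappa}$. The right side of (20) is then at least
$$C^{-1}s^{\frac12+4\kappa}-Cs^{1-62\kappa}.$$
If $s_0$ is small, the second term is at most half the first. Since $s\ge C^{-1}b(a'-a)$, Theorem B follows. ∎
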